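\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notations}[thm]{Notations}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\numberwithin{equation}{section}

\begin{document}

\title{Small divisors and breathers for nonlinear Schr\"odinger equations on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

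Let $(M,g)$ be a smooth, compact, connected surface without boundary, with Laplace--Beltrami operator $\Delta$. We study the cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_t u+\Delta u=\eps|u|^2u,\qquad \eps=\pm1 .
\end{equation}
Our aim is to construct exact solutions with two frequencies,
\begin{equation}\label{form}
u(t,x)=\e^{-i\lambda t}\,U(\omega t,x),\qquad U\in C^\infty(\T\times M),\quad \T=\R/2\pi\Z .
\end{equation}
We assume no symmetry of $M$, nothing about its geodesic flow, and nothing about the spacing of its eigenvalues.

\begin{defi}
A solution \eqref{form} is a standing wave if $U$ depends only on $x$. It is a breather of frequency $\omega$ if $t\mapsto|u(t,\cdot)|^2$ has minimal period $2\pi/\omega$.
\end{defi}

Standing waves solve an elliptic equation, whereas breathers lead to a small divisor problem. Our main result solves this problem on a general surface.

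\begin{thm}\label{main}
Suppose that $-\Delta$ has a simple eigenvalue $E>0$, with real eigenfunction $\phi$. Then for almost every $\omega>0$ such that $\eps(\omega-E)>0$, equation \eqref{nls} has a sequence of breathers $\e^{-i\lambda_nt}U_n(\omega t,x)$ of frequency $\omega$. They satisfy $\lambda_n\to(\omega^2-E^2)/2E$ and
$$U_n(\theta,x)=\sqrt{|\lambda_n|}+a_n\,(E\cos\theta-i\omega\sin\theta)\,\phi(x)+o(a_n)$$
uniformly on $\T\times M$, where $a_n\neq0$ and $a_n\to0$.
\end{thm}

For a generic metric on any surface all eigenvalues are simple \cite{Uhlenbeck}. The theorem therefore applies, for instance, to generic metrics of negative curvature. Choosing $\omega$ close to $E$ gives arbitrarily small breathers.

The motivation comes from the following works. Burq, G\'erard and Tzvetkov solved the Cauchy problem for \eqref{nls} on every compact surface \cite{BGT2}, and found an instability on the sphere caused by coherent states \cite{BGT1}. Thomann \cite{Thomann} removed the symmetry from this picture: near a stable nondegenerate closed geodesic he built standing waves up to an error $O(h^\infty)$, and they yield the same instability (see also \cite{ACMT}). Those solutions are approximate, and describe the flow for a limited time. On the flat torus, recent progress on long time instability starts instead from exact invariant tori, namely the finite-gap solutions of the one-dimensional equation \cite{GHHMP,Chen}. It is natural to ask whether exact invariant tori, other than circles of standing waves, exist on a general surface.

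Small divisor constructions for nonlinear wave and Schr\"odinger equations are available in dimension one \cite{CW}, on flat tori \cite{B95,B98,EK,BB,BM}, on Zoll manifolds \cite{BBP}, and on compact Lie groups and homogeneous spaces \cite{BP,BCP}. All of them use an explicit description of the spectrum to show that the small divisors form well separated clusters. No such description exists for a general metric. As far as we know, Theorem \ref{main} is the first result of this kind which needs none. The only information on the high eigenvalues $E_j$ of $-\Delta$ that we use is the upper bound in Weyl's law,
\begin{equation}\label{weyl}
\#\{j:E_j\le \tau\}\le C(1+\tau),\qquad \tau\geq0 .
\end{equation}

We deduce Theorem \ref{main} from a Lyapunov centre theorem near any nondegenerate real standing wave. It requires two assumptions.

\begin{assumption}\label{A1}
There are $\lambda_*\in\R$ and a real function $Q\in C^\infty(M)$ such that $-\Delta Q-\lambda_*Q+\eps Q^3=0$, and $-\Delta-\lambda_*+3\eps Q^2$ is invertible.
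\end{assumption}

By the implicit function theorem, $Q$ belongs to a smooth family $Q_\lambda$ of real standing waves, for $\lambda$ near $\lambda_*$. The oscillations of frequency $\omega$ around $Q_\lambda$ are governed by the self-adjoint operator on $L^2(M)^2$
$$\cL(\lambda,\omega)=\begin{pmatrix}H_\lambda-\omega&\eps Q_\lambda^2\\ \eps Q_\lambda^2&H_\lambda+\omega\end{pmatrix},\qquad H_\lambda=-\Delta-\lambda+2\eps Q_\lambda^2 .$$
We identify a pair $(\psi_1,\psi_{-1})$ with the function $\psi_1\e^{-i\theta}+\psi_{-1}\e^{i\theta}$.

Suppose that for some $\omega_*>0$ the kernel of $\cL(\lambda_*,\omega_*)$ is spanned by one real unit vector $\Psi_*$, and that
\begin{equation}\label{transv}
\langle\partial_\lambda\cL(\lambda_*,\omega_*)\Psi_*,\Psi_*\rangle\ne0 .
\end{equation}
Then on a compact interval $J\subset(0,\infty)$ around $\omega_*$ there are smooth maps $\lambda_*(\omega)$ and $\Psi_\omega$, with $\lambda_*(\omega_*)=\lambda_*$, such that
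$$\ker\cL(\lambda_*(\omega),\omega)=\R\Psi_\omega,\qquad\langle\Psi_\omega,\Psi_*\rangle=1 .$$
We take $J$ so small that \eqref{transv} and the invertibility in Assumption \ref{A1} persist along this curve.

\begin{assumption}\label{A2}
There is such a frequency $\omega_*$. Moreover, for every integer $\ell\ge2$, the operator $\cL(\lambda_*(\omega),\ell\omega)$ is invertible for almost every $\omega\in J$.
\end{assumption}

\begin{thm}\label{general}
Under Assumptions \ref{A1} and \ref{A2}, there are measurable sets $\mathcal C_a\subset J$, defined for small $a>0$, with $|J\setminus\mathcal C_a|\to0$ as $a\to0$ and with the following property. For each $\omega\in\mathcal C_a$, equation \eqref{nls} has a solution \eqref{form} such that
$$|\lambda-\lambda_*(\omega)|\le \sqrt a,\qquad\|U-Q_\lambda-a\Psi_\omega\|_{L^\infty}\le Ca^{3/2}.$$
\end{thm}

\begin{rem}
The proof uses only \eqref{weyl}, elliptic regularity, and the fact that $H^2(M)$ is an algebra. It therefore applies unchanged to surfaces with smooth boundary under the Neumann condition, in particular to planar domains. It also applies within the functions invariant under a group of isometries, and $E$ then only has to be simple in that class.
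\end{rem}

\begin{rem}
We do not treat solutions with more than two frequencies, nor multiple eigenvalues in general. The dimension matters as well. The key estimate compares the size of the time-dependent part of $|u|^2$ with the mean density of eigenvalues, and this density is unbounded in dimension three or more.
\end{rem}

The paper is organized as follows. Section \ref{sec2} builds approximate solutions by truncating the Fourier series in $\theta$. We make no attempt to separate the small divisors. We show instead that, for most $\omega$, each dyadic block of Fourier indices contains a short interval across which the linearized equation transmits almost nothing. We call such an interval a barrier. Two barriers per block are enough for a Newton iteration to converge. In Section \ref{sec3} we pass to the limit and prove the two theorems.

Several tools are classical. The truncated Newton scheme and the exclusion of parameters by monotonicity of eigenvalues come from \cite{CW,B95,BB}, and the first step is the bifurcation argument of \cite{CR}. Lemma \ref{thouless} combines the conjugation method of Combes and Thomas \cite{CT} with the link between decay and density of states found by Thouless \cite{Thouless}, in the spirit of the subharmonic arguments of \cite{Herman,BG}. Lemma \ref{sieve} is an inequality of large sieve type. What is new is their use to produce barriers from \eqref{weyl} alone.

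\begin{notations}
We work with functions $f=\sum_{\ell\in\Z}f_\ell(x)\e^{-i\ell\theta}$ whose coefficients $f_\ell$ are real. This class is stable under products, and under conjugation since $(\bar f)_\ell=f_{-\ell}$. We set $D=i\partial_\theta$, so that $(Df)_\ell=\ell f_\ell$, and
$$\|f\|^2=\sum_\ell\|f_\ell\|_{L^2}^2,\qquad\|f\|_0=\sum_\ell\|f_\ell\|_{L^2},\qquad\|f\|_2=\sum_\ell\|f_\ell\|_{H^2}.$$
Then $\|f\|\le\|f\|_0$, and $\|fh\|_r\le C\|f\|_2\|h\|_r$ for $r=0,2$. The scalar product and the unmarked operator norms refer to $\|\cdot\|$.

For $\Lambda\subset\Z$, $\Pi_\Lambda$ is the projection on the indices $\ell\in\Lambda$, and $\Pi_\Lambda L\Pi_\Lambda$ is the compression of $L$ to $\Lambda$. We write $\Pi_n$ for the projection on $|\ell|\le n$, and $\Pi_n^\perp=1-\Pi_n$. The constants $c,C>0$ never depend on $N$, $N_0$, $k$, $a$ or $\omega$, unless we say so.
\end{notations}

\section{The Galerkin construction}\label{sec2}

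The function \eqref{form} solves \eqref{nls} if and only if
$$F(\lambda,U):=(-\Delta-\lambda-\omega D)U+\eps|U|^2U=0 .$$
The derivative of $F$ in $U$ is the self-adjoint operator
$$L_{\lambda,U}=-\Delta-\lambda-\omega D+\eps T_U,\qquad T_Uh=2|U|^2h+U^2\bar h .$$
We regard $\omega$ and $a$ as parameters and set $U=Q_\lambda+aW$. The unknown is $X=(\lambda,W)$, subject to $\langle W,\Psi_*\rangle=1$, and we write $|X|=|\lambda|+\|W\|_2$. After division by $a$ the equation becomes
\begin{equation}\label{eqE}
\cE(X):=L_{\lambda,Q_\lambda}W+\eps aQ_\lambda(2|W|^2+W^2)+\eps a^2|W|^2W=0 .
\end{equation}
For $a=0$ it has the solution $X_{-1}=(\lambda_*(\omega),\Psi_\omega)$.

We have $d\cE(X)(\mu,h)=L_{\lambda,U}h+\mu b$. Here $b=\partial_\lambda\cE(X)$ is a polynomial of degree at most two in $W,\bar W$, with coefficients independent of $\theta$. The second derivative of $\cE$ is bounded from $|\cdot|$ to $\|\cdot\|_0$ near $X_{-1}$.

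Let $\cM_N(X)$ be the restriction of $\Pi_Nd\cE(X)$ to the pairs $(\mu,h)$ with $h=\Pi_Nh$ and $\langle h,\Psi_*\rangle=0$. It is a Fredholm operator of index zero. We measure its inverse from $\|\cdot\|_0$ to $|\cdot|$.

The goal of this section is the following statement, in which $s=2000$ and $\eta=\sqrt a$.

\begin{prop}\label{galerkin}
For every $\alpha>0$ there are $N_0$ and $a_0>0$ such that the following holds for $0<a\le a_0$, with $N_k=2^kN_0$. There are measurable sets $J\supset\cG_0\supset\cG_1\supset\cdots$ with $|J\setminus\cG_k|\le\alpha$, and for $\omega\in\cG_k$ there is $X_k=(\lambda_k,W_k)$ such that
\begin{itemize}
\item[(a)] $W_k=\Pi_{N_k}W_k$, \ $\langle W_k,\Psi_*\rangle=1$ \ and \ $\Pi_{N_k}\cE(X_k)=0$;
\item[(b)] $|X_k-X_{k-1}|\le\eta N_k^{-s}$;
\item[(c)] $\cM_{N_k}(X_k)$ has an inverse of norm at most $N_k^5$;
\item[(d)] $\|\Pi^\perp_{N_k/2}W_k\|_2\le\eta N_k^{-s-10}$.
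\end{itemize}
\end{prop}

\subsection{Preliminaries: barriers for the linearized operator}

Given a large integer $N$, we set
$$R=N^{1/100},\qquad\cA=\{\ell\in\Z:N/8\le|\ell|\le2N\}.$$

\begin{prop}\label{linear}
Given $C_0>0$, there are $\beta>0$ and $N_*$ with the following property. Let $N\ge N_*$ and $\cG\subset J$. Suppose that to each $\omega\in\cG$ are associated $\lambda(\omega)\in\R$ and $V(\omega)$ such that
\begin{equation}\label{H1}
V=\Pi_RV,\qquad|\lambda|+\|V\|_2\le C_0,\qquad\|DV\|_2\le\beta ,
\end{equation}
and such that, whenever $|\omega-\omega'|\le N^{-1/2}$,
\begin{equation}\label{H2}
|\lambda(\omega)-\lambda(\omega')|+\|V(\omega)-V(\omega')\|_2\le N^{1/5}|\omega-\omega'|+N^{-4}.
\end{equation}
Then for all $\omega\in\cG$ outside a measurable set of measure at most $N^{-1/4}$, the operator $L=L_{\lambda,V}$ has two properties.
\begin{itemize}
\item[(i)] Its compression $L_\cA$ to $\cA$ is invertible, and $\|L_\cA^{-1}f\|_2\le N^4\|f\|_0$.
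\item[(ii)] There are sets $\Lambda_1\subset\{N/4\le|\ell|\le N/2\}$ and $\Lambda_2\subset\{N/2<|\ell|\le N\}$, and integers $m_1\in\Lambda_1$, $m_2\in\Lambda_2$, both positive, such that for $j=1,2$ and all $h$ with $\|h\|_2<\infty$,
\begin{equation}\label{barrier}
\big\|[L,\Pi_{m_j}]h\big\|_0\le N\|\Pi_{\Lambda_j}Lh\|_0+N^{-20}\|\Pi_{N/8}^\perp h\|_0 .
\end{equation}
\end{itemize}
\end{prop}

The sets $\Lambda_j$ are the barriers. By \eqref{barrier}, a solution of $Lh=0$ on $\Lambda_j$ can be cut at $m_j$ with a very small error. The proof rests on two lemmas. The first bounds a conjugated resolvent on the real axis, with a loss that depends only on the nearby eigenvalues.

\begin{lem}\label{thouless}
Let $A$ be self-adjoint and bounded below, with compact resolvent. Suppose that its eigenvalues $\mu_i$, repeated with multiplicity, grow at least linearly. Let $K$ be bounded and invertible, preserving the domain of $A$, with $\|KAK^{-1}-A\|\le y/2$ for some $y>0$. Then for every real $\sigma$ outside the spectrum,
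$$\|K(A-\sigma)^{-1}K^{-1}\|\le\frac2y\prod_i\coth\frac{\pi|\sigma-\mu_i|}{4y}.$$
\end{lem}

\begin{proof}
The product $P(z)=\prod_i\tanh\frac{\pi(\mu_i-z)}{4y}$ converges locally uniformly for $|\mathrm{Im}\,z|<2y$. Each factor has modulus at most $1$ in the strip $|\mathrm{Im}\,z|\le y$, and modulus $1$ on its boundary. Keeping only the factor of the nearest eigenvalue, we get $|P(z)|\le Cy^{-1}\mathrm{dist}(z,\mathrm{spec}\,A)$ in the strip. Hence
$$z\longmapsto P(z)K(A-z)^{-1}K^{-1}$$
is holomorphic and bounded there. On the boundary $\|(A-z)^{-1}\|\le1/y$, so a Neumann series gives $\|(KAK^{-1}-z)^{-1}\|\le2/y$. By the three lines theorem our function has norm at most $2/y$ in the whole strip. It remains to divide by $|P(\sigma)|$.
\end{proof}

We shall use that the total loss caused by one eigenvalue is proportional to $y$:
\begin{equation}\label{loss}
\int_\R\log\coth\frac{\pi|\sigma|}{4y}\,d\sigma=\pi y .
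\end{equation}
The second lemma says that few arithmetic progressions avoid a large set.

\begin{lem}\label{sieve}
Let $\cS\subset\R$ be a bounded measurable set of positive measure, and let $0<\delta\le1$. Then
$$\big|\{\omega\in J:\mathrm{dist}(\omega\Z,\cS)>\delta\}\big|\le\frac{C}{\delta|\cS|}.$$
\end{lem}

\begin{proof}
Let $\chi\in C_0^\infty(-1,1)$ have integral $1$, and set $f=\mathbf 1_\cS*\delta^{-1}\chi(\cdot/\delta)$. Then $\hat f(0)=|\cS|$ and $|\hat f(\xi)|\le C(1+\delta|\xi|)^{-1}|\hat{\mathbf 1}_\cS(\xi)|$.

If $\mathrm{dist}(\omega\Z,\cS)>\delta$, then $f$ vanishes on $\omega\Z$, and Poisson's formula gives $\sum_{m\in\Z}\hat f(2\pi m/\omega)=0$. We isolate the term $m=0$ and apply the Cauchy--Schwarz inequality to the others:
\begin{equation}\label{cs}
|\cS|^2\le\frac C\delta\sum_{m\ne0}\big|\hat{\mathbf 1}_\cS(2\pi m/\omega)\big|^2 .
\end{equation}
Integrate the right side over $\omega\in J$, and substitute $\xi=2\pi m/\omega$ in each term. The Jacobian is at most $C/|m|$, and a given $\xi$ occurs only for $c|\xi|\le|m|\le C|\xi|$. The integral is therefore at most $C\delta^{-1}\|\hat{\mathbf 1}_\cS\|_{L^2}^2\leq C\delta^{-1}|\cS|$. Markov's inequality concludes the proof.
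\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Cut $J$ into at most $CN^{1/2}$ intervals $I$ of length at most $N^{-1/2}$. We treat separately each interval that meets $\cG$. By \eqref{H1}, $T_V$ is bounded and changes $|\ell|$ by at most $2R$.

\medskip\noindent\emph{Step 1: proof of (i).}
Let $S$ be multiplication by $1$ on the indices $\ell>0$ and by $\omega^{-1}$ on the indices $\ell<0$. Set $\tilde L(\omega)=SL_\cA S$. The contribution of $-\Delta-\omega D$ to $\tilde L$ is
$$-\Delta-\omega\ell\quad(\ell>0),\qquad\quad\omega^{-2}(-\Delta)+\omega^{-1}|\ell|\quad(\ell<0).$$
In both cases its derivative in $\omega$ is at most $-cN$. The rest of $\tilde L$ is bounded and is controlled by \eqref{H2}. By the min-max principle, the ordered eigenvalues $\nu_i(\omega)$ of $\tilde L(\omega)$ satisfy, for large $N$,
$$\nu_i(\omega')\le\nu_i(\omega)-cN(\omega'-\omega)+CN^{-4}\qquad(\omega<\omega'\text{ in }I\cap\cG).$$
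Thus $\{\omega\in I\cap\cG:|\nu_i(\omega)|\le N^{-2}\}$ lies in an interval of length $CN^{-3}$. By \eqref{weyl} and the min-max principle, this set is empty unless $i\le CN^2$. Summing over $i$ and $I$, we exclude a set of measure at most $CN^{-1/2}$.

For the other frequencies $\|L_\cA^{-1}\|\le CN^2$. If $L_\cA h=f$, the equation gives $\|\Delta h\|\le CN^3\|f\|$. As there are $O(N)$ indices, $\|h\|_2\le CN^{7/2}\|f\|_0$. This proves (i).

\medskip\noindent\emph{Step 2: decay for half of the energies.}
Let $B$ be an even integer with $0\le B-60R\log N\le2$. Let $A(\omega)$ be the compression of $-\Delta-\lambda-\omega D+2\eps|V|^2$ to $\{0,\dots,B\}$, extended to complex coefficients, and put $K=\e^{D/R}$.

Conjugation by $K$ multiplies the $m$-th Fourier coefficient of $|V|^2$ by $\e^{m/R}$, and only $|m|\le2R$ occurs. Hence
$$\|KA(\omega)K^{-1}-A(\omega)\|\le\frac CR\,\big\|D|V|^2\big\|_2\le\frac y2,\qquad\text{with }y=\frac{C_1\beta}R,$$
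where $C_1$ depends only on $M$ and $C_0$.

Fix $\omega_I\in I\cap\cG$, and let $\mu_i$ be the eigenvalues of $A(\omega_I)$. Since $A(\omega_I)\ge-\Delta-CB$, the bound \eqref{weyl} gives
\begin{equation}\label{count}
\#\{i:\mu_i\le\tau\}\le CB\tau\qquad(\tau\ge N).
\end{equation}
Let $\Sigma$ be either of the intervals
$$\Sigma_1=\omega_I\,[0.3N,\,0.4N],\qquad\Sigma_2=\omega_I\,[0.7N,\,0.8N].$$
By \eqref{count}, the eigenvalues above $2\max\Sigma$ contribute at most $1$ to the next integral when $N$ is large. To the others we apply \eqref{loss} and \eqref{count}. This gives
$$\int_\Sigma\ \sum_i\log\coth\frac{\pi|\sigma-\mu_i|}{4y}\,d\sigma\le CyBN+1\le C\beta N\log N+1,$$
with $C$ independent of $\beta$. Since $|\Sigma|\ge cN$, the integrand is at most $C\beta\log N+1$ on a set $\cS\subset\Sigma$ with $|\cS|\ge|\Sigma|/2$.

We now fix $\beta$ so that this last constant satisfies $C\beta\le1/50$. This is the only point where the smallness of $\beta$ is used. Lemma \ref{thouless} gives, for large $N$,
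\begin{equation}\label{good}
\|K^{\pm1}(A(\omega_I)-\sigma)^{-1}K^{\mp1}\|\le CRN^{1/50}\le N^{1/16}\qquad(\sigma\in\cS).
\end{equation}
The two signs correspond to adjoint operators.

\medskip\noindent\emph{Step 3: choice of the barriers.}
Apply Lemma \ref{sieve} to $\cS$ with $\delta=N^{-1/8}$. Summing over $I$ and the two choices of $\Sigma$, we exclude a set of measure at most $CN^{1/2}N^{-7/8}=CN^{-3/8}$. Together with Step 1, this is less than $N^{-1/4}$.

For any remaining $\omega\in I\cap\cG$ there are $n\in\Z$ and $\sigma\in\cS$ with $|\omega n-\sigma|\le2N^{-1/8}$. Set
$$\Lambda=\{n\le|\ell|\le n+B\},\qquad m=n+B/2 .$$
Since $\omega_In$ is within $CN^{1/2}$ of $\Sigma$, the set $\Lambda$ has the position required in (ii).

Write the compression $L_\Lambda$ as a $2\times2$ block matrix according to the sign of $\ell$, and conjugate it by $\e^{\pm|D|/R}$. We examine the blocks in turn.

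The term $V^2\bar h$ exchanges the two signs. So the positive block of $L_\Lambda$ is $A(\omega)-\omega n$, after a shift of the indices. By \eqref{H2}, it differs from $A(\omega_I)-\sigma$, after conjugation, by at most
$$C\big(BN^{-1/2}+N^{-3/10}+N^{-1/8}\big)=o(N^{-1/16}).$$
By \eqref{good}, its conjugate has an inverse of norm at most $2N^{1/16}$.

The conjugate of the negative block is $-\Delta+\omega|\ell|+O(1)$, so its inverse has norm at most $C/N$. The conjugated off-diagonal blocks are bounded. The Schur complement formula now shows that $L_\Lambda$ is invertible, with
\begin{equation}\label{weighted}
\big\|\e^{\pm|D|/R}L_\Lambda^{-1}\e^{\mp|D|/R}\big\|\le N^{1/8}.
\end{equation}
As $L_\Lambda^{-1}$ is self-adjoint, its norm equals its spectral radius. Hence also $\|L_\Lambda^{-1}\|\le N^{1/8}$.

\medskip\noindent\emph{Step 4: proof of \eqref{barrier}.}
For any $h$ we have
$$\Pi_\Lambda h=L_\Lambda^{-1}\big(\Pi_\Lambda Lh-f\big),\qquad f=\eps\Pi_\Lambda T_V(1-\Pi_\Lambda)h .$$
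The function $f$ is supported where $|\ell|$ is within $2R$ of $n$ or of $n+B$, and $\|f\|\le C\|\Pi_{N/8}^\perp h\|_0$.

The commutator $[L,\Pi_m]h=\eps[T_V,\Pi_m]h$ depends only on the $h_\ell$ with $\big||\ell|-m\big|\le2R$. These indices are at distance at least $B/2-4R$ from the support of $f$. We apply \eqref{weighted} to the two ends of this support, with one sign for each. Since $\e^{-B/2R}\le N^{-30}$, we obtain
$$\|[L,\Pi_m]h\|_0\le CR^{1/2}N^{1/8}\big(\|\Pi_\Lambda Lh\|_0+N^{-30}\|\Pi_{N/8}^\perp h\|_0\big).$$
This implies \eqref{barrier} for large $N$.
\end{proof}

\subsection{The nonlinear iteration and proof of Proposition \ref{galerkin}}

We use Proposition \ref{linear} with
$$C_0=1+\sup_{\omega\in J}\big(|\lambda_*(\omega)|+\|Q_{\lambda_*(\omega)}\|_2\big).$$
We first choose $N_0$, a large power of $2$, and then $a_0$. Errors written $O(\cdot)$ are measured in the norm $\|\cdot\|_0$.

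\medskip\noindent\emph{Step 0: the first approximation.}
For $a=0$, the operator $\cM_{N_0}(X_{-1})$ is block diagonal. Its block $\ell=0$ is invertible by Assumption \ref{A1}. Its block $|\ell|=1$ is
$$(\mu,h)\longmapsto\cL h+\mu\,(\partial_\lambda\cL)\Psi_\omega,\qquad\langle h,\Psi_*\rangle=0,$$
which is invertible by \eqref{transv}. These two inverses are bounded uniformly on $J$. The other blocks are the operators $\cL(\lambda_*(\omega),\ell\omega)$ with $2\le\ell\le N_0$.

Choose a power of two $n_1\ge N_*$ such that the sum of $N^{-1/4}$ over all dyadic $N\ge n_1$ is at most $\alpha/3$, and such that \eqref{H2} holds for $N\geq n_1$ with $\lambda=\lambda_*(\omega)$ and $V=Q_\lambda$. Apply Proposition \ref{linear}(i) to this family for all dyadic $N\in[n_1,N_0]$. Outside a set of measure $\alpha/3$, the blocks with $n_1\le\ell\le N_0$ have inverses of norm at most $N_0^4$.

By Assumption \ref{A2}, the finitely many blocks with $2\le\ell<n_1$ are invertible almost everywhere. If $N_0$ is large, their inverses obey the same bound outside another set of measure $\alpha/3$. Let $\cG_0$ be what remains of $J$.

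The implicit function theorem gives, for small $a$ and uniformly on $\cG_0$, a solution $X_0$ of (a) with $|X_0-X_{-1}|\le C(N_0)\,a$. Since $\eta=\sqrt a$ and $\Psi_\omega=\Pi_1\Psi_\omega$, properties (b), (c) and (d) hold for $k=0$ once $a_0$ is small.

\medskip
Assume now that $X_0,\dots,X_k$ have been constructed. Write $N=N_k$ and $U_k=Q_{\lambda_k}+aW_k$. Summing (b), we get
\begin{equation}\label{tail}
\|\Pi_n^\perp W_k\|_2\le2\eta n^{-s}\quad(n\ge1),\qquad\|W_k\|_2+\|DW_k\|_2\le C .
\end{equation}
Note also that $R^{-s}=N^{-20}$.

\medskip\noindent\emph{Step 1: choice of $\cG_{k+1}$.}
We claim that for $0\le j\le k$ and $\omega,\omega'\in\cG_j$,
\begin{equation}\label{lip}
|\omega-\omega'|\le N_j^{-14}\quad\Longrightarrow\quad|X_j(\omega)-X_j(\omega')|\le N_j^7|\omega-\omega'| .
\end{equation}
Let $Y=X_j(\omega)-X_j(\omega')$. Use (b), together with the claim for $j-1$, or with the smoothness of $X_{-1}$ if $j=0$. This gives $|Y|\le2N_j^{-7}$. Subtracting the two equations (a) and using (c), we find
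$$|Y|\le CN_j^5\big(|Y|^2+|\omega-\omega'|\big).$$
The quadratic term is absorbed by the left side, and \eqref{lip} follows.

Let $j$ be the largest index with $N_j\le R$, or $j=-1$ if there is none. By (b), $|X_k-X_j|\le2N^{-20}$. So for $\omega,\omega'\in\cG_k$ with $|\omega-\omega'|\le N^{-1/2}$,
$$|X_k(\omega)-X_k(\omega')|\le CR^7|\omega-\omega'|+4N^{-20}.$$
Consequently $\lambda=\lambda_k$ and $V=\Pi_RU_k$ satisfy \eqref{H2}. They also satisfy \eqref{H1}, because $\|DV\|_2\le Ca\le\beta$.

We define $\cG_{k+1}$ by removing from $\cG_k$ the exceptional set of Proposition \ref{linear}. The total measure removed over all $k$ is at most $\sum_kN_k^{-1/4}\le\alpha/3$. From now on $\omega\in\cG_{k+1}$ and $L=L_{\lambda_k,V}$. By \eqref{tail},
\begin{equation}\label{trunc}
\|(L_{\lambda_k,U_k}-L)h\|_0\le CN^{-20}\|h\|_0,\qquad\|\Pi_{N/2}^\perp b\|_0\le CN^{-s},
\end{equation}
where $b=\partial_\lambda\cE(X_k)$.

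\medskip\noindent\emph{Step 2: inversion of $\cM_{2N}(X_k)$.}
Let $f=\Pi_{2N}f$ with $\|f\|_0=1$. Split it into $f_1=\Pi_{N/2}f$ and $f_2=f-f_1$, and set
$$(\mu,h_1)=\cM_N(X_k)^{-1}f_1,\qquad h_2=L_\cA^{-1}f_2 .$$
These have norms at most $N^5$ and $N^4$, by (c) and (i). We cut each of them in the barrier on which its source vanishes.

By \eqref{trunc},
$$\Pi_N(Lh_1+\mu b)=f_1+O(N^{-15}),\qquad\text{hence}\qquad\Pi_{\Lambda_2}Lh_1=O(N^{-15}).$$
On the other hand $\Pi_\cA Lh_2=f_2$, so that $\Pi_{\Lambda_1}Lh_2=0$. The barrier estimate \eqref{barrier} gives
$$[L,\Pi_{m_2}]h_1=O(N^{-14}),\qquad[L,\Pi_{m_1}]h_2=O(N^{-16}).$$
Put $h=\Pi_{m_2}h_1+\Pi_{m_1}^\perp h_2$. Then $\langle h,\Psi_*\rangle=0$ and $|(\mu,h)|\le2N^5$. Using \eqref{trunc} once more,
\begin{align*}
\cM_{2N}(X_k)(\mu,h)&=\Pi_{m_2}(Lh_1+\mu b)+\Pi_{2N}\Pi^\perp_{m_1}Lh_2+O(N^{-14})\\
&=f+O(N^{-14}).
\end{align*}
A Neumann series turns $f\mapsto(\mu,h)$ into an exact right inverse of norm at most $4N^5$. Since the index is zero, it is the inverse of $\cM_{2N}(X_k)$.

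\medskip\noindent\emph{Step 3: the next approximation.}
The first term of \eqref{eqE} preserves $|\ell|$. By (a), $\cE(X_k)$ is thus the part with $|\ell|>N$ of the quadratic and cubic terms. In a product that reaches these indices, either one factor has an index of modulus above $N/2$, or two factors have indices of modulus above $N/4$. Therefore
\begin{equation}\label{residual}
\|\cE(X_k)\|_0\le C\|\Pi_{N/2}^\perp W_k\|_2+C\|\Pi_{N/4}^\perp W_k\|_2^2\le C\eta N^{-s-10},
\end{equation}
by (d) and \eqref{tail}. With Step 2, the contraction principle yields a solution $X_{k+1}$ of (a) such that
\begin{equation}\label{newton}
|X_{k+1}-X_k|\le8N^5\|\cE(X_k)\|_0\le\eta(2N)^{-s}.
\end{equation}
This is (b). The operator $\cM_{2N}(X_{k+1})$ differs from $\cM_{2N}(X_k)$ by at most $CN^{-s}$. Its inverse therefore has norm at most $8N^5$, which gives (c). Moreover \eqref{tail} now holds for $W_{k+1}$.

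\medskip\noindent\emph{Step 4: decay beyond the barrier.}
Write $W=W_{k+1}$ and $U_{k+1}=V+Z$. Then $\|Z\|_2\le CN^{-20}$, and $Z_\ell=aW_\ell$ for $|\ell|>R$.

We expand the equation $\Pi_\cA F(\lambda_{k+1},V+Z)=0$ around $(\lambda_k,V)$. The terms without $Z$ have indices of modulus at most $3R$, so they disappear. What is left is $a\Pi_\cA LW$, the term $(\lambda_k-\lambda_{k+1})\Pi_\cA Z$, and terms at least quadratic in $Z$. In each of the latter, one factor $Z$ has an index of modulus at least $N/24$. Dividing by $a$, we get
$$\|\Pi_\cA LW\|_0\le CN^{-20}\|\Pi^\perp_{N/25}W\|_2 .$$
By \eqref{barrier}, it follows that
$$\|[L,\Pi_{m_1}]W\|_0\le CN^{-19}\|\Pi^\perp_{N/25}W\|_2 .$$
The function $\Pi_{m_1}^\perp W$ is supported in $\cA$ and satisfies
$$L_\cA\,\Pi_{m_1}^\perp W=\Pi_\cA\Pi_{m_1}^\perp LW-\Pi_\cA[L,\Pi_{m_1}]W .$$
We apply (i), and recall that $m_1\le N$. This gives
\begin{equation}\label{gain}
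\|\Pi_N^\perp W_{k+1}\|_2\le CN^{-15}\|\Pi^\perp_{N/25}W_{k+1}\|_2 .
\end{equation}
By \eqref{tail} the right side is at most $C\eta N^{-s-15}\le\eta(2N)^{-s-10}$. This is (d) for $k+1$, and Proposition \ref{galerkin} is proved. \qed

\section{Breathers for the nonlinear Schr\"odinger equation}\label{sec3}

\subsection{Convergence and regularity}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $\alpha>0$ and $a\le a_0(\alpha)$, and let $\omega\in\bigcap_k\cG_k$. By (b), $X_k$ converges to some $X=(\lambda,W)$ with $|X-X_{-1}|\le\eta$, and $DW_k$ converges as well. By \eqref{residual}, $\cE(X)=0$. Hence $U=Q_\lambda+aW$ defines a solution of \eqref{nls}, and it satisfies the bounds of the theorem.

It remains to show that $U$ is smooth. In this paragraph the constants may depend on the solution and on $s'$. Suppose that
$$|X_k-X_{k-1}|\le CN_k^{-s'}\qquad\text{for all }k,$$
for some $s'\ge s$. Then $\|\Pi_n^\perp W_k\|_2\le Cn^{-s'}$, and \eqref{gain} gives $\|\Pi^\perp_{N_k/2}W_k\|_2\le CN_k^{-s'-15}$. The first inequalities in \eqref{residual} and \eqref{newton} then give
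$$|X_{k+1}-X_k|\le CN_k^{-s'-10}.$$
So $s'$ can be replaced by $s'+10$, and hence taken arbitrarily large. It follows that $U\in C^\infty(\T;H^2(M))$. Elliptic regularity, applied repeatedly to
$$-\Delta U=(\lambda+\omega D)U-\eps|U|^2U,$$
shows that $U\in C^\infty(\T\times M)$.

Finally, let $\alpha=\alpha(a)$ tend to $0$ so slowly that $a\le a_0(\alpha(a))$, and set $\mathcal C_a=\bigcap_k\cG_k$.
\end{proof}

\subsection{The bifurcation from constant states}

\begin{proof}[Proof of Theorem \ref{main}]
For $\eps\lambda>0$, the constant $Q_\lambda=\sqrt{|\lambda|}$ is a standing wave, and $\eps Q_\lambda^2=\lambda$. Assumption \ref{A1} holds unless $-2\lambda$ is an eigenvalue of $-\Delta$.

On an eigenfunction with eigenvalue $E_j$, the operator $\cL(\lambda,\ell\omega)$ acts as the matrix
$$\begin{pmatrix}E_j+\lambda-\ell\omega&\lambda\\ \lambda&E_j+\lambda+\ell\omega\end{pmatrix}.$$
Set $\lambda_*(\omega)=(\omega^2-E^2)/2E$. This has the sign of $\eps$ for the frequencies under consideration. At $\lambda=\lambda_*(\omega)$ the determinant of the matrix is
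\begin{equation}\label{det}
E_j(E_j-E)+\omega^2\Big(\frac{E_j}E-\ell^2\Big).
\end{equation}

For $\ell=1$ this equals $(E_j-E)(E_j+\omega^2/E)$, which vanishes only when $E_j=E$. Since $E$ is simple, the kernel of $\cL(\lambda_*(\omega),\omega)$ is spanned by
$$\big((E+\omega)\phi,\,(E-\omega)\phi\big),$$
that is, by the function $2(E\cos\theta-i\omega\sin\theta)\phi$. All four entries of $\partial_\lambda\cL$ are equal to $1$. Its quadratic form on this vector is therefore $4E^2\|\phi\|_{L^2}^2\neq0$, which is \eqref{transv}.

For $\ell\ge2$, the expression \eqref{det} is not identically zero in $\omega$. Indeed its first term vanishes only for $E_j\in\{0,E\}$, and then the coefficient of $\omega^2$ is not zero. So $\cL(\lambda_*(\omega),\ell\omega)$ is invertible for all but countably many $\omega$.

Thus, apart from a countable set, every $\omega_*>0$ with $\eps(\omega_*-E)>0$ is interior to an interval $J$ on which Theorem \ref{general} applies. Countably many of these intervals suffice to cover all such $\omega_*$.

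Fix one of them, and choose $a_n'\to0$ with $\sum_n|J\setminus\mathcal C_{a_n'}|<\infty$. By the Borel--Cantelli lemma, almost every $\omega\in J$ belongs to $\mathcal C_{a_n'}$ for all large $n$. The corresponding solutions have the stated expansion, where $a_n$ is $a_n'$ times a nonzero constant coming from the normalization of $\Psi_\omega$. Their densities are
$$|u_n(t,x)|^2=|\lambda_n|+2a_nE\sqrt{|\lambda_n|}\;\phi(x)\cos\omega t+o(a_n).$$
For large $n$ the first Fourier coefficient in time is not zero, so the minimal period is $2\pi/\omega$. Hence $u_n$ is a breather of frequency $\omega$.
\end{proof}

\end{document}
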